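\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title{Global regularity of critical SQG with the restricted fractional Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the critically dissipative SQG equation in a smooth bounded planar domain, with the dissipation and the Biot--Savart law both given by the restricted (integral) half-Laplacian. We prove global wellposedness for smooth data of any size which vanish on the boundary, and show that every weak solution with $L^2$ data instantly becomes smooth in the interior and $C^{1/2}$ up to the boundary. The exponent is optimal. For every nonnegative nonzero datum, the velocity diverges like $\dist(x,\partial\Om)^{-1/2}$ at all positive times and does not belong to $L^2$.
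\end{abstract}

\maketitle

\section{Introduction}

\subsection{Critical SQG in bounded domains}

Let $\Om\subset\R^2$ be a bounded domain with $C^\infty$ boundary. This paper concerns the critically dissipative surface quasi-geostrophic (SQG) equation
\begin{equation}\label{eq:SQG}\tag{SQG}
\partial_t\theta+u\cdot\nabla\theta+\La\theta=0\quad\text{in }\Om,\qquad
\La f(x)=\frac1{2\pi}\pv\int_{\R^2}\frac{f(x)-f(y)}{|x-y|^3}\dd y,
\end{equation}
in which the velocity is recovered from
\begin{equation}\label{eq:BS}\tag{BS}
u=\nabla^\perp\psi,\qquad \La\psi=\theta\quad\text{in }\Om,
\end{equation}
under the exterior Dirichlet condition
\begin{equation}\label{eq:EDC}\tag{EDC}
\theta=\psi=0\quad\text{in }\R^2\setminus\Om .
\end{equation}
The operator $\La=(-\Delta)^{1/2}$, acting on functions which vanish outside $\Om$, is called the \emph{restricted} or \emph{integral} half-Laplacian. It is one of the two standard Dirichlet realizations of $(-\Delta)^{1/2}$. The other is the \emph{spectral} operator $\La_D$, the square root of the Dirichlet Laplacian.

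In the absence of a boundary, global regularity for critical SQG is due to Kiselev--Nazarov--Volberg \cite{KNV} and Caffarelli--Vasseur \cite{CV}; other proofs are in \cite{KN,CoVi}. In bounded domains the theory has been developed for $\La_D$. Constantin--Ignatova obtained weak solutions, interior Lipschitz bounds and a criterion for boundary regularity \cite{CI1,CI2,CI3}. Stokols--Vasseur \cite{SV} proved H\"older continuity up to the boundary, and Constantin--Ignatova--Nguyen \cite{CIN} proved global wellposedness; see also \cite{Iw,AL}.

For the restricted operator, the boundary theory without drift is well understood \cite{RS1,RS2,Gr,AR}. A drift has the same order as $\La$, and even a constant one changes the boundary exponent through its normal component \cite{FR}. See \cite[Section 7]{XZ} for a recent discussion of the obstruction created by drifts which reach the boundary. We know of no result on boundary regularity or uniqueness for \eqref{eq:SQG}--\eqref{eq:EDC}, even for short times. Here we settle the global regularity problem for this system and determine the exact boundary behavior of its solutions.

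\subsection{Main Results}

Functions on $\Om$ are always extended by zero. Let $V$ be the space of $f\in H^{1/2}(\R^2)$ vanishing outside $\Om$, with the norm $\norm{f}_V=\norm{\La^{1/2}f}_{L^2}$. Let $G:V^*\to V$ be the inverse of $\La$, so that $\psi=G\theta$. A \emph{weak solution} with datum $\theta_0\in L^2(\Om)$ is a function
\[
\theta\in L^\infty_{loc}([0,\infty);L^2(\Om))\cap L^2_{loc}([0,\infty);V)
\]
which satisfies $\partial_t\theta+\dv(u\theta)+\La\theta=0$ and $\theta(0)=\theta_0$ against test functions in $C_c^\infty([0,\infty)\times\Om)$. We take the representative which is weakly continuous in $L^2$.

Fix $\rho\in C_c^\infty(\R^2)$ which equals the signed distance to $\partial\Om$ near $\partial\Om$, with $\Om=\{\rho>0\}$, and with $\rho\le 1/e$ and $|\nabla\rho|\le1$ in $\Om$. We set
\[
d=\max(\rho,0),\qquad X=\nabla^\perp\rho\cdot\nabla .
\]
Thus $d$ is comparable to the distance from the boundary, and $X$ is the tangential derivative. We call $f\in C^\infty(\Om)$ \emph{tempered} if for each $k\ge0$ there is $N$ such that $d^N|\nabla^kf|$ is bounded. Let $\cS$ be the class of tempered functions satisfying
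\begin{equation}\label{eq:S}
|f|\le Cd^{1/2},\qquad |\nabla f|\le Cd^{-1/2},\qquad |Xf|\le C_\eps d^{1/2-\eps}\quad\text{for all }\eps>0 .
\end{equation}
A family is \emph{bounded in $\cS$} if all these constants and exponents can be chosen uniformly. The first two bounds give $\cS\subset C^{1/2}(\R^2)$. The class contains every function in $C^\infty(\overline\Om)$ which vanishes on $\partial\Om$, as well as $d^{1/2}C^\infty(\overline\Om)$.

\begin{maintheorem}\label{thm:main}
For every $\theta_0\in L^2(\Om)$ there is a weak solution of \eqref{eq:SQG}--\eqref{eq:EDC}. Every weak solution belongs to $C^1((0,\infty);C^\infty(\Om))$, and $\{\theta(t):t\ge\tau\}$ is bounded in $\cS$ for each $\tau>0$. If $\theta_0\in\cS$, then the weak solution is unique, and $\{\theta(t):t\ge0\}$ is bounded in $\cS$.
\end{maintheorem}

\begin{remark}
Let us comment on the scope of this statement.
\begin{itemize}
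\item There is no assumption on the size or the sign of the data, and weak solutions are not required to satisfy an energy inequality.
\item Two weak solutions which agree at some positive time agree at all later times. We do not claim uniqueness for general $L^2$ data.
\end{itemize}
\end{remark}

The second result shows that the powers $\pm1/2$ in the first two bounds of \eqref{eq:S} are attained, even for data in $C_c^\infty(\Om)$.

\begin{maintheorem}\label{thm:sharp}
Let $\theta$ be a weak solution with $\theta_0\ge0$ and $\theta_0\not\equiv0$. For each $t>0$ there are $c,C>0$ such that, near $\partial\Om$,
\[
c\,d^{1/2}\le\theta(t)\le C\,d^{1/2},\qquad c\,d^{-1/2}\le|u(t)|\le C\,d^{-1/2}.
\]
In particular, $\theta(t)\notin C^\sigma(\overline\Om)$ for any $\sigma>1/2$, and $u(t)\notin L^2(\Om)$.
\end{maintheorem}

\subsection{Discussion on criticality at the boundary}

The equation is called critical because $\theta(t,x)\mapsto\theta(rt,rx)$ preserves both the equation and $\norm{\theta}_{L^\infty}$. In the plane this norm controls $u$ in $BMO$, which is also scale invariant. For $\La_D$ in a half-plane the same is true after odd reflection, and the proof in \cite{CIN} uses a localized version of that reflection.

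Theorem \ref{thm:sharp} shows that there is no such bound for \eqref{eq:BS}. Upon zooming in to scale $r$ at a boundary point, the drift has size $r^{-1/2}$. During the diffusion time $r$, a particle at distance $r$ from the boundary travels the much longer distance $r^{1/2}$. So the drift is \emph{supercritical} at the boundary, for arbitrarily small and smooth data. General supercritical divergence-free drifts can destroy continuity \cite{SVZ}. The linear theory for $BMO$ drifts \cite{CV,KN,NNSW} will therefore be used only in the interior, at scales far below $d$.

\subsection{Ideas and difficulties of the proof}

Write $\{f,g\}=\nabla^\perp f\cdot\nabla g$, so that $u\cdot\nabla\theta=\{\psi,\theta\}$ and $Xf=\{\rho,f\}$. Near the boundary $|\nabla\rho|=1$, and hence
\begin{equation}\label{eq:bracket}
|\{f,g\}|\le|\nabla f|\,|Xg|+|Xf|\,|\nabla g| .
\end{equation}
Every singular normal derivative is thus multiplied by a tangential one. Jeong--Kim--Miura \cite{JKM} combined this pairing with Hardy's inequality to absorb a logarithmic singularity of $\nabla^2u$ for inviscid SQG in the half-plane. We need the same two tools, for a power singularity of $u$ itself. The propagation of tangential regularity goes back to Chemin \cite{Ch}.

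\medskip

\noindent\textbf{Proof of wellposedness}. Interior theory gives crude bounds $|\nabla^k\theta|\le C_kd^{-N_k}$. Their purpose is to make every singular integral bounded in $L^\infty$ up to a factor $\lambda=\log(1/d)$. In particular, the normal velocity $u\cdot\nabla d=-X\psi$ is $O(\lambda)$. This is too large for the barriers $d^a$, but it allows the barrier $\lambda^{-\kappa}$ with a small $\kappa>0$. The resulting decay of $\theta$ improves the bound on $X\psi$, and a few repetitions give $|\theta|\le Cd^{1/2}$.

For the gradient, the main difficulty is the shear $|\nabla u|\sim d^{-3/2}$, which exceeds the dissipation rate $d^{-1}$. We assign different powers of $d$ to $X\theta$ and $\nabla\theta$, and use a weighted form of the nonlinear maximum principle of Constantin--Vicol \cite{CoVi} (see \cite{CI2} for a version with $\La_D$). This argument stops at $|X\theta|\le Cd^{-1/2-\eps}$, the size of the singular solution $x_2^{-1/2}$ of $\La w=0$ in the half-plane. To pass that threshold we take difference quotients along the flow of $X$. They are bounded, so that barriers apply to them. The final estimates are strong enough to close an $L^2$ estimate for the difference of two solutions.

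\medskip

\noindent\textbf{Proof of optimality}. Once the normal velocity is known to be $O(d^{1/2-\eps})$, the function $d^{1/2}+d^{3/4}$ is a subsolution near the boundary. This gives the lower bound on $\theta$. The lower bound on $u$ follows from a boundary expansion of $\nabla\psi$.

\subsection{Outline of the paper}

Section \ref{sec:prelim} contains the time-independent estimates. Theorem \ref{thm:main} is proved in Section \ref{sec:global}, and Theorem \ref{thm:sharp} in Section \ref{sec:sharp}.

\subsection{Notation}

We put $\lambda=\log(1/d)\ge1$ and $\Om_\delta=\{0<d<\delta\}$, and denote by $x^*$ the boundary point nearest to $x$ when $d(x)$ is small. We write
\[
f\in\cO(a)\quad\Longleftrightarrow\quad f\text{ is tempered and }|f|\le C_\eps d^{a-\eps}\text{ for every }\eps>0 .
\]
For a family of functions the bounds are understood to be uniform, and all estimates in Section \ref{sec:prelim} are uniform in this sense. We use a standard mollifier $J_\eps$, and cutoffs $\eta_\delta=\eta(d/\delta)$, where $\eta$ is smooth, $\eta=0$ on $[0,1]$ and $\eta=1$ on $[2,\infty)$. When $\La$ acts on a derivative, that derivative is taken in the sense of distributions on $\R^2$. Constants may always depend on $\Om$ and $\rho$.

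\section{Preliminary Estimates}\label{sec:prelim}

\subsection{Estimates for the Green operator}

The space $C_c^\infty(\Om)$ is dense in $V$. Since $\int_{\R^2\setminus\Om}|x-y|^{-3}\dd y\ge c/d(x)$, we have Hardy's inequality
\begin{equation}\label{eq:hardy}
\norm{d^{-1/2}f}_{L^2}\le C\norm{f}_V .
\end{equation}
It implies that multiplication by $\eta_\delta$ is bounded on $V$ uniformly in $\delta$. Hence $\eta_\delta f\to f$ in $V$ as $\delta\to0$. We shall use the following known results.

\begin{itemize}
\item[(G1)] (\cite{CS,Ku}) The kernel of $G$ is comparable to $|x-y|^{-1}\min\{1,d(x)^{1/2}d(y)^{1/2}|x-y|^{-1}\}$. In particular it is bounded by $C|x-y|^{-1}$ and by $Cd(x)^{1/2}|x-y|^{-3/2}$.
\item[(G2)] (\cite{RS1,Gr}) For $0<\sigma<1/2$ we have $\norm{Gf}_{C^{1/2}(\R^2)}+\norm{Gf/d^{1/2}}_{C^\sigma(\overline\Om)}\le C_\sigma\norm{f}_{L^\infty}$. Moreover, $G$ is a bijection from $C^\infty(\overline\Om)$ onto $d^{1/2}C^\infty(\overline\Om)$. In particular $\La d^{1/2}$ is bounded in $\Om$.
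\item[(G3)] (\cite{AR}) There are $R_0,C>0$ with the following property. Let $z\in\partial\Om$ and $R\le R_0$. If $g\in C(\R^2)$ vanishes outside $\Om$ and $\La g=0$ in $\Om\cap B(z,R)$, then
\[
|\nabla(g/d^{1/2})|\le CR^{-3/2}\norm{g}_{L^\infty}\quad\text{in }\Om\cap B(z,R/2).
\]
\end{itemize}
The last statement is the local boundary Schauder estimate for $g/d^{1/2}$, applied in the domains $R^{-1}(\Om-z)$, whose boundaries are uniformly smooth.

By a \emph{gauge of order $a$} we mean a function $\varphi(s)=s^a(\log(1/s))^\gamma$ on $(0,1/e]$, with $\gamma\in\R$. We record two elementary inequalities:
\begin{gather}
\varphi(s)\le C\varphi(r)\big((s/r)^{a_-}+(s/r)^{a_+}\big)\qquad\text{whenever }a_-<a<a_+,\label{eq:potter}\\
\int_{\Om\cap B(z,s)}d^{\,b}\dd y\le Cs^{2+b}\qquad\text{for }z\in\R^2,\ s>0,\ -1<b\le0.\label{eq:volume}
\end{gather}
Let $|f|\le Cd^{\,b}$ with $b>-1$. Then $f\in V^*$ by \eqref{eq:hardy}, and $G(f\mathbf 1_{\Om_\delta})\to0$ uniformly as $\delta\to0$ by (G1) and \eqref{eq:volume}. Therefore $Gf\in C(\R^2)$.

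Let $I$ be convolution with $(2\pi|x|)^{-1}$, the inverse of $\La$ on $\R^2$. Given $x\in\Om$ and $r=d(x)$, let $\chi_x$ be a rescaled cutoff, equal to $1$ on $B(x,r/4)$ and supported in $B(x,r/2)$. Define
\[
\cT_xg=\int_{\R^2}\frac{r\,|g(y)|}{(r+|x-y|)^3}\dd y .
\]
By \eqref{eq:potter} and \eqref{eq:volume}, we have $\cT_x(\varphi(d))\le C\varphi(r)$ for any gauge of order $a\in(-1,1)$.

\begin{lemma}[Local estimates]\label{lem:local}
Let $r=d(x)$, $\cT_xg<\infty$, and $\La g=f\in L^1_{loc}$ in $B(x,r)$. Then, on $B(x,r/8)$,
\begin{equation}\label{eq:local}
|\nabla^k(g-I(\chi_xf))|\le C_kr^{-k}\big(\cT_xg+r^{-1}\norm{\chi_xf}_{L^1}\big),\qquad k\ge0 .
\end{equation}
If $|f|\le m$ and $|\nabla f|\le mr^{-N}$ on $B(x,r/2)$, with $N\ge1$, then on $B(x,r/8)$
\begin{equation}\label{eq:local-log}
|\nabla g|\le Cr^{-1}\cT_xg+C_N\,m\log(1/r).
\end{equation}
Consequently, for $g\in\cO(1/2)$,
\begin{equation}\label{eq:local-O}
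\begin{aligned}
\La g\in\cO(a)&\quad\Longrightarrow\quad\nabla g\in\cO(\min\{a,-1/2\}),\\
\La g\in\cO(0),\ \nabla\La g\in\cO(a)&\quad\Longrightarrow\quad\nabla^2g\in\cO(\min\{a,-3/2\}).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The function $g-I(\chi_xf)$ is $\La$-harmonic in $B(x,r/4)$, and $\cT_xI(\chi_xf)\le Cr^{-1}\norm{\chi_xf}_{L^1}$. So \eqref{eq:local} is the standard interior estimate for $\La$-harmonic functions. For $h$ supported in $B(x,r/2)$, splitting the singular integral at distance $r^{N+1}$ gives
\[
\norm{\nabla Ih}_{L^\infty}\le C_N\log(1/r)\norm{h}_{L^\infty}+Cr^{N+1}\norm{\nabla h}_{L^\infty}.
\]
The remaining claims follow by taking $h=\chi_xf$ and $h=\nabla(\chi_xf)$.
\end{proof}

In particular, if $f$ is bounded and tempered, then $Gf\in\cO(1/2)$ by (G2) and \eqref{eq:local}. We also note that $\La$ maps a bounded tempered function, or any of its derivatives, to a function which is tempered in $\Om$. This is seen by splitting the function with $\chi_x$.

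\subsection{Barrier and commutator estimates}

\begin{lemma}\label{lem:barrier}
Set $\mu(a)=a\cot(\pi a)$, with $\mu(0)=1/\pi$. For a gauge $\varphi$ of order $a\in(-1,1)$,
\[
\La(\varphi(d))=\frac{\varphi(d)}{d}\,(\mu(a)+o(1))\qquad\text{as }d\to0 .
\]
\end{lemma}

\begin{proof}
Let $r=d(x)\to0$, and rotate so that $\nabla d(x)=e_2$. Consider the functions $z\mapsto\varphi(d(x+rz))/\varphi(r)$, set equal to zero when $x+rz\notin\Om$. They converge to $(1+z_2)^a\mathbf 1_{\{z_2>-1\}}$ almost everywhere and in $C^2(B(0,1/2))$. By \eqref{eq:potter} and \eqref{eq:volume}, with $-1<a_-<0<a_+<1$, they are uniformly integrable against $|z|^{-3}$ on $\{|z|>1/2\}$. We may thus pass to the limit in $\La$ at $z=0$. The claim follows from the classical formula $(-\partial_s^2)^{1/2}s_+^a=\mu(a)s^{a-1}$ for $s>0$.
\end{proof}

Note that $\mu(a)>0$ for $|a|<1/2$, while $\mu(3/4)=-3/4$.

Next let $\xi=\nabla^\perp\rho$ and $\cC=\La X-X\La$. Integrating by parts and using $\dv\xi=0$, we find
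\begin{equation}\label{eq:C}
\cC f(x)=\pv\int(f(x)-f(y))K(x,y)\dd y,\qquad K(x,y)=\frac3{2\pi}\frac{(\xi(x)-\xi(y))\cdot(x-y)}{|x-y|^5},
\end{equation}
for any bounded compactly supported $f$ which is smooth near $x$. The kernel is symmetric and $|K|\le C|x-y|^{-3}$. Hence
\begin{equation}\label{eq:C-sob}
\cC:H^{1/2}(\R^2)\to H^{-1/2}(\R^2)\quad\text{is bounded.}
\end{equation}
The frozen kernel $K_x(z)=\frac3{2\pi}|z|^{-5}(\nabla\xi(x)z)\cdot z$ is even and homogeneous of degree $-3$, and
\begin{equation}\label{eq:frozen}
|K(x,x+z)-K_x(z)|\le C\min\{|z|^{-2},|z|^{-3}\}.
\end{equation}
Let $\cC_x$ be the translation invariant operator defined by \eqref{eq:C} with the kernel $K_x$.

\begin{lemma}\label{lem:comm}
Let $r=d(x)$, $B=B(x,r/8)$ and $N\ge4$. If $f$ is smooth on $B(x,r)$, then
\begin{equation}\label{eq:C-point}
|\cC f(x)|+|\cC_xf(x)|\le Cr^{-1}(|f(x)|+\cT_xf)+C_N\log(1/r)\sup_B|\nabla f|+Cr^N\sup_B|\nabla^2f| .
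\end{equation}
In particular, if $f\in\cO(1/2)$ and $\nabla f\in\cO(q)$ with $q\le-1/2$, then $\cC f\in\cO(q)$.
\end{lemma}

\begin{proof}
The region $|z|>r/8$ gives the first term, and $r^N<|z|\le r/8$ gives the second. In $|z|\le r^N$ we expand $f$ to first order. The linear term vanishes against the even kernel $K_x$, and is integrable against $K-K_x$ by \eqref{eq:frozen}.
\end{proof}

\subsection{Key estimates on the stream function}

The next three lemmas treat the normal velocity, the tangential velocity, and their $L^2$ counterparts.

\begin{lemma}[Normal velocity]\label{lem:normal}
Let $\varphi$ be a gauge of order $a\in(-1,1/2)$. If $f$ is tempered and $|f|\le\varphi(d)$, then
\[
|XGf|\le C\lambda\,\varphi(d).
\]
\end{lemma}

\begin{proof}
Let $r=d(x)$. By \eqref{eq:local-log} we may assume that $r$ is small. Put $R_j=2^{j+1}r$ and write $f=\sum_{j\ge0}f_j$. Here $f_0$ is the restriction of $f$ to $B(x^*,4r)$, and $f_j$ is its restriction to $\{R_j\le|y-x^*|<2R_j\}$ for $j\ge1$. Choose
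\[
-1<a_-<\min\{a,0\},\qquad\max\{a,0\}<a_+<1/2 .
\]
From (G1), \eqref{eq:potter} and \eqref{eq:volume},
\[
\norm{Gf_j}_{L^\infty}\le C\varphi(r)R_j(R_j/r)^{a_+}.
\]
Since $f_0=f$ on $B(x,r)$, the bound \eqref{eq:local-log} gives $|\nabla Gf_0(x)|\le C\varphi(r)\log(1/r)$. For $j\ge1$ we apply (G3) with $R=\min\{R_j,R_0\}$, which is comparable to $R_j$ whenever $f_j\ne0$. As $Xd=0$, we obtain
\[
|XGf_j(x)|=r^{1/2}\,|X(Gf_j/d^{1/2})(x)|\le C\varphi(r)(r/R_j)^{1/2-a_+},
\]
which is summable in $j$.
\end{proof}

\begin{lemma}[Tangential velocity]\label{lem:tangential}
Let $f$ be bounded and tempered, let $g=Gf$, and let $A$ be the boundary value of $g/d^{1/2}$. Near $\partial\Om$ we have, for every $\eps>0$,
\begin{equation}\label{eq:expansion}
\Big|\nabla g(x)-\frac{A(x^*)}{2\,d(x)^{1/2}}\nabla d(x)\Big|\le C_\eps d(x)^{-\eps}.
\end{equation}
Moreover, $\cC g\in\cO(0)$.
\end{lemma}

\begin{proof}
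Fix $x$ with $r=d(x)$ small and $0<\eps<1/2$. Set $n=\nabla d(x)$ and
\[
P(y)=A(x^*)\,((y-x^*)\cdot n)_+^{1/2},\qquad E=g-P .
\]
We have $|\rho(y)-(y-x^*)\cdot n|\le C|y-x^*|^2$. Together with (G2), this gives $|E(y)|\le C_\eps|y-x^*|^{1-\eps}$ on $\R^2$, and hence $\cT_xE\le C_\eps r^{1-\eps}$.

An operator with an even kernel homogeneous of degree $-3$ is a superposition of one-dimensional half-Laplacians. Since $\mu(1/2)=0$, it annihilates $P$ in the half-plane $(y-x^*)\cdot n>0$, as observed in \cite{RS2}. In particular $\La E=f$ in $B(x,r)$, and $\cC_xP(x)=0$. Lemma \ref{lem:local} shows that $|\nabla E|\le C_\eps r^{-\eps}$ on $B(x,r/8)$, which is \eqref{eq:expansion}. It also bounds $\nabla^2E$ there by a power of $1/r$.

Finally, $|\cC g(x)-\cC_xg(x)|\le C$ by \eqref{eq:frozen} and $g\in C^{1/2}(\R^2)$. On the other hand, \eqref{eq:C-point} gives $|\cC_xg(x)|=|\cC_xE(x)|\le C_\eps r^{-\eps}\log(1/r)$.
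\end{proof}

\begin{lemma}[$L^2$ estimates]\label{lem:L2}
We have
\begin{gather}
\norm{d^{1/2}\nabla Gf}_{L^2(\Om)}+\norm{XGf}_{L^2(\Om)}\le C\norm{f}_{L^2},\label{eq:L2}\\
\norm{d^{-1/2}XGf}_{L^2(\Om)}\le C\norm{f}_V .\label{eq:L2-V}
\end{gather}
For $\chi\in C_c^\infty(\Om)$, the operator $\chi\nabla G$ is bounded on $L^2(\Om)$ and on $V$.
\end{lemma}

\begin{proof}
The last claim holds because $Gf-If$ is $\La$-harmonic in $\Om$ and $\nabla I$ is the Riesz transform.

Let $f\in C_c^\infty(\Om)$ and $g=Gf$. By (G2) and $Xd=0$, we have $Xg\in d^{1/2}C^\infty(\overline\Om)\subset V$. Also $\La Xg=Xf+\cC g$ in $\Om$. Therefore, by \eqref{eq:C-sob},
\[
\norm{Xg}_V\le\norm{Xf}_{V^*}+\norm{\cC g}_{V^*}\le C\norm{f}_V .
\]
Thus $XG$ is bounded on $V$, and \eqref{eq:L2-V} follows from \eqref{eq:hardy}. It is also bounded on $V^*$, since $G:V^*\to V$ and $X:V\to V^*$. By interpolation it is bounded on $L^2(\Om)$.

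It remains to treat $d^{1/2}\nabla g$. By (G1), $|g|\le Cd^{1/2}H$, where $H=\mathbf 1_\Om(|\cdot|^{-3/2}*|f|)$ satisfies $\norm{H}_{L^2}\le C\norm{f}_{L^2}$. Let $B=B(x,r/8)$ with $r=d(x)$, and let $M$ be the Hardy--Littlewood maximal operator. Then $\cT_xg\le Cr^{1/2}\inf_BMH$, and \eqref{eq:local} yields
\[
\norm{d^{1/2}\nabla g}_{L^2(B)}\le C\norm{f}_{L^2(B(x,r/2))}+C\norm{MH}_{L^2(B)} .
\]
We square and sum over a Whitney covering of $\Om$.
\end{proof}

\section{Global wellposedness}\label{sec:global}

\subsection{Preliminary remarks on weak solutions}

Let $D=\Om$ or $D=\R^2$, and consider the linear problem
\begin{equation}\label{eq:linear}
\partial_tw+\dv(vw)+\La w=F\quad\text{in }(0,T)\times D,\qquad w(0)=w_0,
\end{equation}
with $w_0$ and $F$ square integrable. An \emph{energy solution} is a distributional solution in $L^\infty_tL^2\cap L^2_tV$, where $V$ is replaced by $H^{1/2}(\R^2)$ if $D=\R^2$.

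We call $v$ \emph{regular} if it is divergence-free, supported in a compact subset of $D$, and bounded along with all its spatial derivatives. For such $v$ the variational theory gives a unique energy solution. It is bounded if $w_0$ and $F$ are. When $F=0$ it preserves nonnegativity, and the energy estimate, the maximum principle and Nash's argument give
\begin{equation}\label{eq:basic}
\norm{w(t)}_{L^2}\le\norm{w_0}_{L^2},\qquad\norm{w(t)}_{L^\infty}\le\min\{\norm{w_0}_{L^\infty},\,Ct^{-1}\norm{w_0}_{L^2}\}.
\end{equation}
None of these bounds depends on $v$, because the drift drops out when the equation is tested with a function of $w$.

\begin{lemma}\label{lem:linear}
Assume one of the following:
\begin{enumerate}
\item $D=\Om$ and $v=\nabla^\perp G\theta$ for some $\theta\in L^\infty_tL^2\cap L^2_tV$;
\item $D=\R^2$, and $v\in L^2_tH^{1/2}$ is divergence-free and compactly supported.
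\end{enumerate}
Then \eqref{eq:linear} has exactly one energy solution. It is the weak limit of the solutions with regular drifts $v_n\to v$ in $L^2_tL^2_{loc}(D)$ and forces $F_n\to F$ in $L^2$.
\end{lemma}

\begin{proof}
Such $v_n$ are obtained by mollifying $\nabla^\perp(\eta_{1/n}G\theta)$ in the first case and $v$ in the second. Every weak limit of the corresponding solutions solves \eqref{eq:linear}. So it suffices to show that an energy solution $w$ with $w_0=F=0$ vanishes.

Take $H\in C_c^\infty((0,T)\times D)$. The same approximation provides a \emph{bounded} energy solution of
\[
-\partial_t\omega-\dv(v\omega)+\La\omega=H,\qquad\omega(T)=0 .
\]
Let $\eta=\eta_\delta$ in the first case and $\eta=1$ in the second. Write $f_\eps=J_\eps f$ and $R_\eps(f)=(vf)_\eps-v_\eps f_\eps$. Integrating $\partial_t(\eta w_\eps\omega_\eps)$ over $(0,T)\times D$, we get for small $\eps$
\begin{equation}\label{eq:dual}
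\begin{aligned}
\iint\eta w_\eps H_\eps={}&\iint\big(w_\eps\omega_\eps\,v_\eps\cdot\nabla\eta+\eta w_\eps\La\omega_\eps-\eta\omega_\eps\La w_\eps\big)\\
&+\iint\big(R_\eps(w)\cdot\nabla(\eta\omega_\eps)+R_\eps(\omega)\cdot\nabla(\eta w_\eps)\big).
\end{aligned}
\end{equation}
As in \cite{CET}, $R_\eps(f)$ is bounded by averages of products of increments of $v$ and of $f$ over distances at most $\eps$. Near the support of $\eta$ both $v$ and $w$ belong to $L^2_tH^{1/2}$ (see Lemma \ref{lem:L2}), so their increments are $o(\eps^{1/2})$ in $L^2_{t,x}$. Hence, on this support,
\[
\norm{R_\eps(w)}_{L^1}=o(\eps),\quad\norm{\nabla(\eta\omega_\eps)}_{L^\infty}=O(\eps^{-1}),\quad\norm{R_\eps(\omega)}_{L^2}=o(\eps^{1/2}),\quad\norm{\nabla(\eta w_\eps)}_{L^2}=O(\eps^{-1/2}).
\]
The second line of \eqref{eq:dual} therefore tends to zero as $\eps\to0$. If $D=\R^2$, this gives $\iint wH=0$.

If $D=\Om$, we next let $\delta\to0$. The two terms containing $\La$ cancel in the limit, since $\eta_\delta f\to f$ in $V$. Only the normal velocity enters the remaining term, so
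\[
\Big|\iint w\omega\,v\cdot\nabla\eta_\delta\Big|\le C\norm{\omega}_{L^\infty}\int_0^T\!\!\int_{\Om_{2\delta}}\frac{|w|}{d^{1/2}}\,\frac{|XG\theta|}{d^{1/2}}\longrightarrow0
\]
by \eqref{eq:hardy} and \eqref{eq:L2-V}. Again $\iint wH=0$, and $w=0$.
\end{proof}

It follows that \emph{every} weak solution $\theta$ of \eqref{eq:SQG} satisfies \eqref{eq:basic}, and is nonnegative if $\theta_0$ is. The first bound in \eqref{eq:basic} and weak continuity give
\begin{equation}\label{eq:initial}
\theta(t)\to\theta_0\quad\text{in }L^2\text{ as }t\to0 .
\end{equation}

The existence of a weak solution is standard. Put $\theta_n(t)=\theta_0$ for $t\le0$, and solve \eqref{eq:linear} with $F=0$ on successive intervals of length $1/n$, using the regular drift
\[
v_n(t)=\nabla^\perp J_{1/(2n)}\big(\eta_{1/n}G\theta_n(t-1/n)\big).
\]
The sequence is bounded in $L^\infty_tL^2\cap L^2_tV$, and $\partial_t\theta_n$ is bounded in $L^2(0,T;H^{-3}_{loc}(\Om))$. As $V$ embeds compactly in $L^2(\Om)$, a subsequence converges in $L^2((0,T)\times\Om)$ for every $T$, to a limit $\theta$. By Lemma \ref{lem:L2}, $v_n\to\nabla^\perp G\theta$ in $L^2(0,T;L^2_{loc}(\Om))$. Thus $\theta$ is a weak solution.

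\medskip

From now on $\theta$ is an arbitrary weak solution, and
\[
L=\partial_t+u\cdot\nabla+\La .
\]
We prove the two regularity assertions of Theorem \ref{thm:main} together, with the following convention. Unless a time interval is specified, \emph{each estimate holds uniformly for $t\ge\tau$, for every $\tau>0$, with constants depending on $\tau$. If $\theta_0\in\cS$, we take $\tau=0$ instead.} For example, \eqref{eq:basic} gives $|\theta|\le C$.

\subsection{Interior regularity}

We use two known estimates for \eqref{eq:linear} on $[0,T]\times\R^2$, with $T\le1$, a regular drift and $w_0=0$.

\begin{itemize}
\item[(D1)] If $\norm{v}_{L^\infty_tBMO}\le B$, then $\norm{w}_{L^\infty_tC^\alpha}\le C\norm{F}_{L^\infty_tL^4}$, where $\alpha\in(0,1/2)$ and $C$ depend only on $B$.
\item[(D2)] If $\norm{v}_{L^\infty_tC^{j,\alpha}}\le B$, with $j\ge0$ and $0<\alpha<1$, then $\norm{w}_{L^\infty_tC^{j+1,\alpha}}\le C_{j,\alpha,B}\norm{F}_{L^\infty_tC^{j,\alpha}}$.
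\end{itemize}
Indeed, the H\"older estimate for divergence-free $BMO$ drifts \cite{CV,KN,NNSW}, combined with Nash's bound and scaling, shows that the propagator satisfies
\[
\norm{S(t,s)f}_{L^\infty}+(t-s)^\alpha[S(t,s)f]_{C^\alpha}\le C(t-s)^{-1/2}\norm{f}_{L^4}.
\]
Duhamel's formula then gives (D1). Statement (D2) is the estimate of Silvestre \cite{Si} when $j=0$, and follows by differentiating the equation when $j\ge1$.

\begin{lemma}\label{lem:interior}
For each $k$ there is $N_k$, independent of $\tau$, such that $|\nabla^k\theta|\le C_kd^{-N_k}$. Moreover $\theta\in C^1([\tau,\infty);C^\infty(\Om))$.
\end{lemma}

\begin{proof}
Fix $k$, a positive time $t_0\ge\tau$, and $x_0\in\Om$, and let $r=d(x_0)$. Both $\theta$ and $\psi$ are bounded for $t\ge\tau/2$. By \eqref{eq:local},
\begin{equation}\label{eq:split}
u=\nabla^\perp I(\chi_{x_0}\theta)+u^\flat,\qquad|\nabla^ju^\flat|\le C_jr^{-j-1}\quad\text{on }B(x_0,r/8).
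\end{equation}
Let $\ell=cr^N$ with $c$ small. If $\tau>0$, we take $N=3$ and require $\ell\le\tau/2$. If $\tau=0$, we take $N\ge3$ so large that $\ell^j|\nabla^j\theta_0|\le C$ on $B(x_0,r/2)$ for $j\le k+2$.

\medskip

\noindent\textit{Rescaling.} We pass to a moving frame, as in \cite{CV}. Put $t_1=\max\{t_0-\ell,0\}$, and solve $\dot z=(J_\ell u)(t,z)$ on $[t_1,t_0]$ with $z(t_0)=x_0$. By \eqref{eq:split}, $|J_\ell u|\le C(\log(1/\ell)+1/r)$ on $B(x_0,r/16)$. Hence $B(z(t),4\ell)\subset B(x_0,r/16)$ on $[t_1,t_0]$ if $c$ is small. With $t=t_1+\ell s$, define
\[
\Theta(s,y)=\theta(t,z(t)+\ell y),\qquad U(s,y)=u(t,z(t)+\ell y)-\dot z(t).
\]
Then $|\Theta|\le C$ on $\R^2$, and $\partial_s\Theta+\dv(U\Theta)+\La\Theta=0$ in $B_4=B(0,4)$.

The bounds which follow do not depend on $(t_0,x_0)$. Since $J_1U(s,0)=0$ and $\ell\le r^2$, \eqref{eq:split} bounds $U$ in $BMO(B_4)\cap L^4(B_4)$. For $\chi_1\in C_c^\infty(B_4)$, it also bounds $U-\nabla^\perp I(\chi_1\Theta)$, with all its spatial derivatives, on compact subsets of the interior of $\{\chi_1=1\}$. Thus a local $C^{j,\alpha}$ bound for $\Theta$ implies one for $U$.

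\medskip

\noindent\textit{Localization.} Take $\chi,\chi_1\in C_c^\infty(B_4)$ with $\chi_1=1$ near the support of $\chi$. Multiplying by $\chi_1$ the stream function of $U$ which vanishes at the origin, we obtain a compactly supported divergence-free field $v$, equal to $U$ on the support of $\chi$. It is bounded in $L^\infty_sBMO$, and belongs to $L^2_sH^{1/2}$.

If $t_1>0$, let $\zeta(s)$ be a cutoff vanishing near $s=0$. Then $w=\zeta\chi\Theta$ is an energy solution of \eqref{eq:linear} on $\R^2$, with zero initial value and
\[
F=\zeta'\chi\Theta+\zeta\Theta\,U\cdot\nabla\chi+\zeta[\La,\chi](\chi_1\Theta)-\zeta\chi\La((1-\chi_1)\Theta).
\]
If $t_1=0$, we take $\zeta=1$ and subtract $\chi\Theta(0)$ from $w$. This adds $-(v\cdot\nabla+\La)(\chi\Theta(0))$ to $F$.

The commutator $[\La,\chi]$ has order zero, and the last term in $F$ is smooth. So $F$ is bounded in $L^\infty_s(L^2\cap L^4)$. By mollification and Lemma \ref{lem:linear}, both (D1) and (D2) apply to $w$. The first gives a bound for $\Theta$ in $L^\infty_sC^\alpha$ on a smaller cylinder. Now suppose that $\Theta$ is bounded in $L^\infty_sC^{j,\alpha}$ on some cylinder, with $j<k$. After shrinking the cutoffs, $v$ and $F$ are bounded in $L^\infty_sC^{j,\alpha}(\R^2)$, and (D2) gains one derivative. After $k$ steps we obtain $|\nabla^k\theta(t_0,x_0)|\le C\ell^{-k}$.

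The equation now shows that every $\nabla^k\theta$ is locally Lipschitz in time. Hence $u$, $\La\theta$ and their spatial derivatives are continuous in $(t,x)$, and the last assertion follows.
\end{proof}

\subsection{Decay at the boundary}\label{subsec:decay}

\subsubsection{Comparison principle}

We do not yet know that $\theta$ is continuous up to $\partial\Om$, so we use a comparison principle which needs no boundary values. The functions in the next lemma are $C^1$ in $t$ with values in $C^2(\Om)$, and are integrable in $x$.

\begin{lemma}\label{lem:compare}
Let $\delta>0$, and consider times $t\in[\tau_0,T]$. Suppose that there is $\Psi>0$, tending to $\infty$ at $\partial\Om$ uniformly in $t$, with $L\Psi\ge0$ in $\Om_\delta$.
\begin{enumerate}
\item Let $w$ be bounded above, with $Lw\le0$ in $\Om_\delta$. If $w\le0$ in $\Om\setminus\Om_\delta$ and at $t=\tau_0$, then $w\le0$.
\item Let $\Phi=\Phi(x)>0$. Let $w$ be bounded, with $|Lw|+|w|\le A\,L\Phi$ in $\Om_\delta$ and $|w|\le A\Phi$ in $\Om\setminus\Om_\delta$. Then $|w|\le CA\Phi$ for $t\ge\tau_1>\tau_0$, where $C$ depends only on $\tau_1-\tau_0$. If also $|w(\tau_0)|\le A\Phi$, then $|w|\le A\Phi$ for $t\ge\tau_0$.
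\end{enumerate}
\end{lemma}

\begin{proof}
If $w-\eps\Psi$ is positive somewhere, it attains a positive maximum at a point with $t>\tau_0$ and $x\in\Om_\delta$. There its time derivative is nonnegative and its gradient vanishes. Also $\La(w-\eps\Psi)>0$, because the function is zero outside $\Om$. This contradicts $L(w-\eps\Psi)\le0$, and (1) follows as $\eps\to0$.

For (2), take a smooth $\zeta(t)\in[0,1]$ with $\zeta(\tau_0)=0$ and $\zeta=1$ for $t\ge\tau_1$, and apply (1) to $\pm\zeta w-(1+\norm{\zeta'}_{L^\infty})A\Phi$. For the last claim take $\zeta=1$.
\end{proof}

Since $u\cdot\nabla d=-X\psi$, Lemma \ref{lem:barrier} gives, for $|a|<1$,
\begin{equation}\label{eq:Lbarrier}
L(d^a\lambda^\gamma)=d^{a-1}\lambda^\gamma\Big(\mu(a)-\Big(a-\frac\gamma\lambda\Big)X\psi+o(1)\Big)\qquad\text{as }d\to0,
\end{equation}
where $o(1)$ does not depend on time. When $\tau=0$, the initial bounds required in Lemma \ref{lem:compare} will always follow from \eqref{eq:S}.

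\subsubsection{Successive barriers}

We apply Lemma \ref{lem:compare}(2) four times with $w=\theta$.

\medskip

\noindent\textit{Logarithmic decay.} Lemmas \ref{lem:interior} and \ref{lem:normal} give $|X\psi|\le C_0\lambda$ for $t\ge\tau/4$. Let $\kappa=1/(2\pi C_0)$. By \eqref{eq:Lbarrier},
\[
L\lambda^{\pm\kappa}\ge\frac{\lambda^{\pm\kappa}}{4\pi d}\quad\text{near }\partial\Om .
\]
Taking $\Phi=\lambda^{-\kappa}$ and $\Psi=\lambda^\kappa$, we get $|\theta|\le C\lambda^{-\kappa}$ for $t\ge\tau/2$. Lemma \ref{lem:normal} then gives $|X\psi|\le C\lambda^{1-\kappa}=o(\lambda)$. So $L\lambda^{-2}\ge c\lambda^{-2}/d$ near the boundary, and we may take $\Phi=\lambda^{-2}$. We conclude that, for $t\ge\tau$,
\[
|\theta|\le C\lambda^{-2},\qquad|X\psi|\le C\lambda^{-1}.
\]

\medskip

\noindent\textit{Power decay.} The normal velocity now tends to zero at the boundary. Hence \eqref{eq:Lbarrier} gives
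\begin{equation}\label{eq:power}
Ld^a\ge c_ad^{a-1}\quad\text{near }\partial\Om,\qquad|a|<1/2 .
\end{equation}
From here on we use $\Psi=d^{-1/4}$. The choice $\Phi=d^a$ gives $|\theta|\le C_ad^a$ for $0<a<1/2$. By Lemma \ref{lem:normal},
\begin{equation}\label{eq:Xpsi}
X\psi\in\cO(1/2).
\end{equation}

\medskip

\noindent\textit{Sharp decay.} By (G2) and \eqref{eq:Xpsi}, $|Ld^{1/2}|\le C_\eps d^{-\eps}$. Since $\mu(3/4)=-3/4$, it follows that
\begin{equation}\label{eq:sharp-barrier}
L(d^{1/2}\mp d^{3/4})=\pm\big(\tfrac34+o(1)\big)d^{-1/4}.
\end{equation}
Taking $\Phi=d^{1/2}-d^{3/4}$, we arrive at
\begin{equation}\label{eq:decay}
|\theta|\le Cd^{1/2}.
\end{equation}

\subsection{Gradient estimates}

Differentiating \eqref{eq:SQG}, and using the Jacobi identity for $X=\{\rho,\cdot\}$, we have in $\Om$
\begin{equation}\label{eq:derivatives}
L\partial_j\theta=-\{\partial_j\psi,\theta\},\qquad LX\theta=-\{X\psi,\theta\}+\cC\theta,\qquad\La X\psi=X\theta+\cC\psi .
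\end{equation}
Recall that $\psi\in\cO(1/2)$. Lemma \ref{lem:tangential} gives $\nabla\psi\in\cO(-1/2)$ and $\cC\psi\in\cO(0)$. In particular $\psi\in W^{1,1}(\R^2)$, so the distribution $X\psi$ is the continuous function estimated in \eqref{eq:Xpsi}.

\subsubsection{Nonlinear maximum principle}

\begin{lemma}\label{lem:damping}
Let $Z\in\{\partial_1,\partial_2,X\}$ and $a\le-1/2$. If $|LZ\theta|\le Cd^{2a-1/2}$, then $|Z\theta|\le Cd^a$. Consequently, $LZ\theta\in\cO(b)$ implies $Z\theta\in\cO(\min\{-\frac12,\frac b2+\frac14\})$.
\end{lemma}

\begin{proof}
Let $w=\pm Z\theta$. By Lemma \ref{lem:interior} there is $N>0$ such that $d^Nw\to0$ uniformly at the boundary. Set $\Phi=d^a+\eps d^{-N}$. We have $|\nabla^2\Phi|\le C\Phi/d^2$, and $|u\cdot\nabla\Phi|\le C\Phi/d$ by \eqref{eq:Xpsi}. No constant in this proof depends on $\eps$ or on the time $T$ below.

Let $\zeta(t)\in[0,1]$ be smooth, with $\zeta(\tau/2)=0$ and $\zeta=1$ for $t\ge\tau$. If $\tau=0$, let $\zeta=1$. Denote by $Q$ the supremum of $\zeta w/\Phi$ over $[\tau/2,T]\times\Om$. It suffices to bound $Q$, so we may assume that $Q$ is large. Then it is attained at a point $(t,x)$ with $t>\tau/2$ and $x\in\Om$. Put $r=d(x)$ and $W=w(t,x)$, so that $W\ge Qr^{-1/2}$. At this point,
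\begin{equation}\label{eq:transport}
(\partial_t+u\cdot\nabla)w\ge-CW/\zeta-CW/r .
\end{equation}

Let $s\le r/2$. Using a smooth radial cutoff, split the kernel of $\La$ into nonnegative pieces $k_1+k_2$, supported in $\{|z|\le s\}$ and $\{|z|\ge s/2\}$ respectively. Then
\[
\La w(x)=\pv\int(W-w(x+z))k_1(z)\dd z+W\int k_2-\langle w,k_2(\cdot-x)\rangle .
\]
Since $w\le W\Phi/\Phi(x)$ in $\Om$ at time $t$, the first term is at least $-CWs/r^2$. The second equals $c_1W/s$ with $c_1>0$. In the third we move $Z$ onto $k_2$. By \eqref{eq:decay}, its absolute value is at most
\[
C\int_{|z|\ge s/2}(r+|z|)^{1/2}|z|^{-4}\dd z\le C_2r^{1/2}s^{-2}.
\]
Choose $s=4C_2r^{1/2}/(c_1W)$. Then $s\le Cr/Q$, and for large $Q$ we obtain
\[
\La w(x)\ge\frac Ws\Big(c_1-C\frac{s^2}{r^2}-\frac{c_1}4\Big)\ge cW^2r^{-1/2}.
\]
Together with \eqref{eq:transport} and the hypothesis, this gives
\[
cW^2r^{-1/2}\le Cr^{2a-1/2}+CW/\zeta+CW/r .
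\]
Multiply by $\zeta^2r^{1/2}/\Phi(x)^2$. Since $\Phi(x)\ge r^a\ge r^{-1/2}$, we find $cQ^2\le C+CQ$. It remains to let $\eps\to0$ and $T\to\infty$.
\end{proof}

\noindent\textit{First estimates of $X\theta$ and $\nabla\theta$.} Let $p$ and $q$ be the largest numbers not exceeding $-1/2$ such that
\[
X\theta\in\cO(p),\qquad\nabla\theta\in\cO(q).
\]
They exist by Lemma \ref{lem:interior} and the definition of $\cO$, and $q\le p$. From \eqref{eq:local-O}, \eqref{eq:Xpsi} and \eqref{eq:derivatives},
\begin{equation}\label{eq:hessian}
\nabla^2\psi\in\cO(\min\{q,-3/2\}),\qquad\nabla X\psi\in\cO(p),\qquad X\nabla\psi\in\cO(p).
\end{equation}
For the last inclusion we used $|X\nabla\psi-\nabla X\psi|\le C|\nabla\psi|$. Now \eqref{eq:bracket} and Lemma \ref{lem:comm} give
\[
L\partial_j\theta\in\cO(p+\min\{q,-3/2\}),\qquad LX\theta\in\cO(p+q).
\]
By Lemma \ref{lem:damping} and the maximality of $p$ and $q$,
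\[
2q\ge p+\min\{q,-\tfrac32\}+\tfrac12,\qquad2p\ge\min\{-1,\,p+q+\tfrac12\}.
\]
If $q\le-3/2$, the first inequality reads $q\ge p+1/2$, contrary to $q\le p$. Hence $2q\ge p-1$. If $p<-1/2$, the second inequality gives $p\ge q+1/2\ge p/2$, which is impossible for negative $p$. Therefore $p=-1/2$ and $q\ge-3/4$. In summary,
\begin{equation}\label{eq:first}
X\theta,\ \nabla X\psi,\ X\nabla\psi\in\cO(-1/2),\qquad\nabla\theta\in\cO(-3/4),\qquad\nabla^2\psi\in\cO(-3/2).
\end{equation}

\subsubsection{Tangential regularity}

\begin{lemma}\label{lem:improve}
Suppose that $X\theta\in\cO(p)$ and $\nabla\theta\in\cO(q)$, for some $-1/2\le p\le0$ and $-3/4\le q\le-1/2$. Then $X\theta\in\cO(p+q+1)$.
\end{lemma}

\begin{proof}
The function $X\theta+\cC\psi$ belongs to $\cO(p)$. Both $X\psi$ and $G(X\theta+\cC\psi)$ are continuous on $\R^2$ and vanish outside $\Om$, and their difference is $\La$-harmonic in $\Om$. They coincide by the maximum principle. Lemma \ref{lem:normal} therefore gives
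\begin{equation}\label{eq:XXpsi}
X^2\psi\in\cO(p).
\end{equation}

Denote by $f^h$ the composition of $f$ with the time-$h$ flow of $\xi$, where $0\le h\le1$. This flow preserves area and $\rho$. Hence $f\mapsto f^h$ commutes with $X$, respects the bracket, and preserves each class $\cO(a)$ uniformly in $h$. Moreover,
\[
\psi^h-\psi=\int_0^h(X\psi)^s\dd s,\qquad\La(\theta^h)-(\La\theta)^h=\int_0^h\big(\cC(\theta^s)\big)^{h-s}\dd s .
\]
The second identity follows by differentiating $(\La(\theta^s))^{h-s}$ in $s$. Subtracting the equations for $\theta^h$ and $\theta$, we see that $w_h=(\theta^h-\theta)/h$ satisfies
\[
Lw_h=\frac1h\int_0^h\Big(-\{(X\psi)^s,\theta^h\}+\big(\cC(\theta^s)\big)^{h-s}\Big)\dd s .
\]
Near the boundary, \eqref{eq:bracket} bounds the bracket by
\[
|\nabla(X\psi)^s|\,|(X\theta)^h|+|(X^2\psi)^s|\,|\nabla\theta^h| .
\]
By \eqref{eq:first} and \eqref{eq:XXpsi}, this is at most $C_\eps(d^{p-1/2-\eps}+d^{p+q-\eps})$. The commutator term is in $\cO(q)$ by Lemma \ref{lem:comm}. Finally $w_h\in\cO(p)$, being an average of the functions $(X\theta)^s$. Thus, for any $a\in(-1/2,p+q+1)$,
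\[
|Lw_h|+|w_h|\le C_ad^{a-1}\quad\text{in }\Om,
\]
uniformly in $h$. Note that $a<1/2$, and that $w_h$ is bounded for each fixed $h>0$. If $\tau=0$, we also have $|w_h(0)|\le C_ad^a$ by \eqref{eq:S}. Lemma \ref{lem:compare}(2) and \eqref{eq:power} now give $|w_h|\le C_ad^a$, uniformly in $h$. We let $h\to0$.
\end{proof}

\noindent\textit{Final estimates of $X\theta$ and $\nabla\theta$.} Starting from \eqref{eq:first}, apply Lemma \ref{lem:improve} with $q=-3/4$ and $p=-1/2,-1/4,0$ in turn. This gives $X\theta\in\cO(1/4)$. Inserting it into \eqref{eq:derivatives}, and using \eqref{eq:bracket} and \eqref{eq:first}, we obtain near the boundary
\[
|L\partial_j\theta|\le|\nabla\partial_j\psi|\,|X\theta|+|X\partial_j\psi|\,|\nabla\theta|\le C_\eps d^{-5/4-\eps}.
\]
In particular $|L\partial_j\theta|\le Cd^{-3/2}$ in $\Om$, and Lemma \ref{lem:damping} applies with $a=-1/2$. We then use Lemma \ref{lem:improve} once more, with $p=0$ and $q=-1/2$. The outcome is
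\begin{equation}\label{eq:final}
|\nabla\theta|\le Cd^{-1/2},\qquad X\theta\in\cO(1/2).
\end{equation}
Lemma \ref{lem:interior}, \eqref{eq:decay} and \eqref{eq:final} prove the regularity assertions of Theorem \ref{thm:main}.

\subsection{Uniqueness}

Let $\theta$ and $\tilde\theta$ be weak solutions with the same datum $\theta_0\in\cS$. Both are bounded in $\cS$ for $t\ge0$. Their difference $f=\tilde\theta-\theta$ satisfies
\[
\partial_tf+\tilde u\cdot\nabla f+\La f=-\{Gf,\theta\}\quad\text{in }\Om .
\]
By \eqref{eq:bracket} and \eqref{eq:final}, we have $|\{Gf,\theta\}|\le C(|\nabla Gf|+d^{-1/2}|XGf|)$ in $\Om$. Hence \eqref{eq:hardy} and \eqref{eq:L2} give
\[
\int_\Om|f|\,|\{Gf,\theta\}|\le C\norm{d^{-1/2}f}_{L^2}\big(\norm{d^{1/2}\nabla Gf}_{L^2}+\norm{XGf}_{L^2}\big)\le C\norm{f}_V\norm{f}_{L^2}.
\]
Multiply the equation by $\eta_\delta f$ and integrate. The transport term equals $-\frac12\int f^2\,\tilde u\cdot\nabla\eta_\delta$, which is $O(\delta)$ by \eqref{eq:Xpsi} and \eqref{eq:decay}. Letting $\delta\to0$, we obtain
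\[
\frac12\norm{f(t)}_{L^2}^2+\int_0^t\norm{f}_V^2\dd s\le C\int_0^t\norm{f}_V\norm{f}_{L^2}\dd s .
\]
Young's and Gronwall's inequalities show that $f=0$. Theorem \ref{thm:main} is proved. \qed

\section{Optimality of the boundary regularity}\label{sec:sharp}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
The upper bounds follow from \eqref{eq:decay} and \eqref{eq:expansion}. We prove the lower bounds at a given time $T>0$. We know that $\theta\ge0$. By \eqref{eq:initial}, there are $0<t_0<t_1<T$ such that $\theta(t)\not\equiv0$ for all $t\in[t_0,t_1]$.

\medskip

\noindent\textit{Positivity in the interior.} Suppose that $\theta(t,x)=0$ for some $t\in[t_0,t_1]$ and $x\in\Om$. This is a minimum, so $\partial_t\theta$ and $\nabla\theta$ vanish there. The equation gives $\int\theta(t,y)|x-y|^{-3}\dd y=0$, which is impossible. Thus $\theta>0$ on $[t_0,t_1]\times\Om$.

\medskip

\noindent\textit{Lower bound for $\theta$.} Let $\Phi=d^{1/2}+d^{3/4}$. By \eqref{eq:power} and \eqref{eq:sharp-barrier}, there is a small $\delta$ such that $L\Phi\le0$ and $Ld^{-1/4}\ge0$ in $\Om_\delta$ for $t\ge t_0$. Fix a nonzero $\chi\ge0$ in $C_c^\infty(\{d>\delta\})$. In $\Om_\delta$ we have $L\chi=\La\chi\le-c<0$. Therefore
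\[
w=(t-t_0)\Phi+C_1\chi
\]
satisfies $Lw\le0$ in $\Om_\delta$ if $C_1$ is large. For small $\eps>0$, positivity gives $\eps w\le\theta$ on $[t_0,t_1]\times(\Om\setminus\Om_\delta)$ and at $t=t_0$. Lemma \ref{lem:compare}(1) then yields $\theta(t_1)\ge c_0\Phi$ for some $c_0>0$.

On $\Om\setminus\Om_\delta$ both $L\Phi$ and $Ld^{-1/4}$ are bounded. So for large $C_2$ we have
\[
L(e^{-C_2t}\Phi)\le0,\qquad L(e^{C_2t}d^{-1/4})\ge0\qquad\text{in all of }\Om,\ t\ge t_1 .
\]
Applying Lemma \ref{lem:compare}(1) with $\delta=1$, for which $\Om_\delta=\Om$, we obtain
\[
\theta(T)\ge c_0e^{-C_2(T-t_1)}d^{1/2}.
\]

\medskip

\noindent\textit{Lower bound for $u$.} By (G1), the kernel of $G$ is at least $c\,d(x)^{1/2}d(y)^{1/2}$. Hence $\psi(T)\ge c\,d^{1/2}$, and the boundary value $A$ of $\psi(T)/d^{1/2}$ has a positive lower bound. The expansion \eqref{eq:expansion}, with $\eps=1/4$, gives
\[
|u(T,x)|\ge\tfrac12A(x^*)\,d(x)^{-1/2}-Cd(x)^{-1/4}\ge c\,d(x)^{-1/2}
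\]
near $\partial\Om$. Since $\int_\Om d^{-1}\dd x=\infty$, we have $u(T)\notin L^2(\Om)$.
\end{proof}

\end{document}
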